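\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Lem}[Def]{Lemma}
\numberwithin{equation}{section}
\def\R{{\mathbf R}}
\def\T{{\mathbf T}}
\def\eps{\varepsilon}
\def\d{\partial}
\def\vt{\vartheta}
\def\OO{{\mathcal O}}
\def\HH{{\mathcal H}}
\def\NN{{\mathcal N}}
\def\CC{{\mathcal C}}
\def\EE{{\mathcal E}}

\begin{document}
\title[Vanishing lifespan for rotating fluids]{Vanishing lifespan for forced\\
inviscid inhomogeneous rotating fluid equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small{\bf Abstract.}
We study the three-dimensional incompressible Euler equations with a
Coriolis force $\eps^{-1}b(x_h)\,u\wedge e_3$, in a vertically periodic
domain. When $b$ is constant, data and forces bounded in $H^s$ give smooth
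solutions on a time interval independent of $\eps$. We prove that this can
fail for smooth positive~$b$. For an explicit class of profiles, a force
tending to zero in all spatial Sobolev norms drives the fluid from rest to a
singularity in a time tending to zero with~$\eps$. For these profiles, and
for a generic perturbation of a constant supported in a disc, a single force
independent of $\eps$ makes the lifespan tend to zero along a sequence. The
proof combines the resonant excitation of a Rossby wave, its parametric
instability, and a cascade of shear layers.}

\medskip

{\small{\bf R\'esum\'e.}
Pour les \'equations d'Euler forc\'ees en rotation rapide autour d'un
vecteur non homog\`ene, on montre que le temps de vie des solutions
r\'eguli\`eres peut tendre vers z\'ero avec le nombre de Rossby, m\^eme si la
donn\'ee initiale est nulle et la force petite. La preuve repose sur
l'excitation r\'esonante d'une onde de Rossby et sur une cascade
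d'instabilit\'es.}

\section{Introduction}

This article is concerned with the lifespan of smooth solutions for an
inviscid fluid whose rotation vector varies in space. Let
$\Omega=\Omega_h\times\T$, where $\Omega_h$ is $\R^2$ or a flat torus, and
write $x=(x_h,x_3)$. The system is
\begin{equation}\label{E}
\begin{aligned}
&\d_tu+u\cdot\nabla u+\frac1\eps\,u\wedge B+\nabla p=f,\\
&\nabla\cdot u=0,\qquad u_{|t=0}=u^0,
\end{aligned}
\end{equation}
where $\eps$ is the Rossby number and $B=b(x_h)e_3$. The function $b$ is
always smooth and bounded together with all its derivatives. For fixed
$\eps$ the Coriolis term is bounded on Sobolev spaces, so the classical
theory~\cite{Kato} applies. If $s\geq3$, $u^0\in H^s$ and $f\in L^1_tH^s$,
there is a unique maximal solution in $H^s$, and higher regularity is
propagated. We call its lifespan $T_\eps(u^0,f)$.

If $b$ is constant, the Coriolis term disappears from the $H^s$ energy
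estimate, and
\begin{equation}\label{unif}
T_\eps(u^0,f)\geq\frac{c_s}{\|u^0\|_{H^s}+\|f\|_{L^1_tH^s}}
\qquad\hbox{for all }\eps>0 .
\end{equation}
This bound is the starting point of the asymptotic theory. In many
situations fast rotation even lengthens the lifespan: see A.~Babin,
A.~Mahalov and B.~Nicolaenko~\cite{BMN} for periodic domains, and
A.~Dutrifoy~\cite{Du} and Y.~Koh, S.~Lee and R.~Takada~\cite{KLT} for the
whole space.

The case of a variable $b$ was studied by I.~Gallagher and
L.~Saint-Raymond~\cite{GSR}, for non-vanishing, compactly supported
perturbations of a constant. They identified the weak limit of viscous
solutions. They also observed \cite[Section~2.4.2]{GSR} that the linear
group is not uniformly bounded on $H^s$, and they singled out existence on a
time interval independent of $\eps$ as the first obstacle to an inviscid
theory. Uniform existence has since been proved in some neighbouring
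problems: by M.~Majdoub and M.~Paicu~\cite{MP} with horizontal viscosity,
for small data or when $B$ depends on one space variable, and by
A.~Dutrifoy, A.~Majda and S.~Schochet~\cite{DMS} and B.~Cheng and
S.~Schochet~\cite{CS} for shallow water equations. For~(\ref{E}) it was not
known, as far as we are aware, whether the obstacle lies in the method or in
the equation. Growth of Sobolev norms does not by itself shorten the
lifespan: solutions independent of $x_3$ are global for every $\eps$.

We shall show that the obstacle lies in the equation. No bound such
as~(\ref{unif}) holds in the class of~\cite{GSR}, whatever the value of~$s$,
because singularities do form in a time tending to zero. Our solutions are
driven by a small smooth force. The case $f=0$ is not settled here.

\subsection{Short wave methods}

Set $J(x)v=\eps^{-1}b(x_h)\,v\wedge e_3$. Let $x(t)$ be a trajectory of a
flow~$u$, and let $M=\nabla u(t,x(t))$ and $J=J(x(t))$. A short wave carried
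by this trajectory has a wave vector $\xi$ and an amplitude $v$ which satisfy
\begin{equation}\label{ray}
\xi'=-M^T\xi,\qquad
v'=-(M+J)v+\frac{\xi\cdot(2M+J)v}{|\xi|^2}\,\xi,\qquad \xi\cdot v=0 ,
\end{equation}
see \cite{CC,FV,LH}. Since $\xi\cdot v=0$, the wave does not interact with
itself at leading order. It may therefore grow until its shear
$v\otimes\xi$ is much larger than $M$, and then amplify a still shorter wave.

The construction of singularities by such cascades, the errors being put in
the force, is due to D.~C\'ordoba and
L.~Mart\'{\i}nez-Zoroa~\cite{CM1,CM2}. For the Euler equations without
rotation, blow-up with a smooth force was obtained by L.~Alp\"oge and
T.~Buckmaster~\cite{AB}. Blow-up without force was obtained by
OpenAI~\cite{OAI} (see the exposition~\cite{Zh}) and by L.~Alp\"oge,
T.~Buckmaster and M.~Coiculescu~\cite{ABC}. The mechanism of
Section~\ref{cascade} is taken from these works. In particular the passage
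from one shear to the next, and the type of model equation that governs it,
come from~\cite{OAI}. We give full proofs, because we need a variable
Coriolis term and bounds which are polynomial in $1/\eps$.

A cascade alone cannot shorten the lifespan, since it is also available when
$b$ is constant. Starting ours requires a wave to be amplified by a large
power of $1/\eps$. We thus have to produce, from a small smooth force and in
a short time, an instability of rate much larger than $|\log\eps|$. This is
the new point of the paper. Suppose that $b$ is constant in a disc and varies
in a surrounding annulus. The annulus traps Rossby waves with $N$ radial
oscillations. Normalize such a wave so that its energy and its vorticity are
of order~$N^2$. We shall see that in the central disc it is a uniform current
of size at least $cN^{1/12}$. A smooth resonant force of unit size, applied in
the disc, therefore creates vorticity at a rate at least $cN^{1/12}$. The
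same force can cancel the self-interaction of the wave. The resulting flow is
parametrically unstable to three-dimensional inertial waves.

\subsection{Main results}

Our assumptions on $b$ are local. We suppose that there are a closed disc
$\{r\leq r_2\}\subset\Omega_h$, with polar coordinates $(r,\theta)$, and
radii $0<r_0<r_1<r_2$, such that:
\begin{itemize}
\item[(H1)] on the disc $b$ is radial and does not vanish, and it is constant
for $r\leq r_0$;
\item[(H2)] $b'$ has a strict sign on $(r_0,r_1)$ and the opposite strict
sign on $(r_1,r_2]$;
\item[(H3)] $rb'(r)$ is monotone in a right neighbourhood of $r_0$ and in a
left neighbourhood of $r_1$.
\end{itemize}
An example in the class of \cite{GSR}, with $(r_0,r_1,r_2)=(1,2,5/2)$, is
\begin{equation}\label{example}
b=1+\exp\Big(-\frac1{(r-1)(3-r)}\Big)\ \hbox{ if }1<r<3,\qquad
b=1\ \hbox{ otherwise.}
\end{equation}

\begin{Thm}\label{main}
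{\sl Assume {\rm(H1)--(H3)} and let $s\geq3$ be an integer. For all small
enough $\eps$ there are a time $T>0$ and a force
$f\in C^\infty([0,T]\times\Omega)$, with
$$
T\leq\frac1{|\log\eps|},\qquad
\sup_{0\leq t\leq T}\|f(t)\|_{H^s}\leq\frac1{|\log\eps|},
$$
such that the solution of~(\ref{E}) with $u^0=0$ is smooth on
$[0,T)\times\Omega$ and
$$
\limsup_{t\to T}\|\nabla u(t)\|_{L^\infty}=+\infty .
$$
Both $u$ and $f$ vanish near $t=0$ and outside $\{r\leq r_2\}\times\T$.}
\end{Thm}

The next result shows that the force can be chosen independent of $\eps$, and
that no symmetry of $b$ is needed. Given $b_0>0$ and a closed disc
$D\subset\Omega_h$, let ${\mathcal B}$ be the set of smooth functions on
$\Omega_h$ equal to $b_0$ outside~$D$. It is a complete metric space for the
$C^\infty$ topology, and the positive functions form an open subset.

\begin{Thm}\label{generic}
{\sl There is a dense $G_\delta$ subset ${\mathcal G}$ of ${\mathcal B}$ with
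the following property. If $b\in{\mathcal G}$, or if $b$ satisfies
{\rm(H1)--(H3)}, there is a force $f\in\bigcap_sC([0,1];H^s(\Omega))$,
independent of $\eps$, such that
$$
\liminf_{\eps\to0}\,T_\eps(0,f)=0 .
$$}
\end{Thm}

\begin{Rem}
{\sl The force in Theorem~\ref{main} is smooth in space and time up to the
singular time. It is small in the norms which appear in~(\ref{unif}), but its
time derivatives are not small, since it oscillates at the frequency of a
Rossby wave. For constant $b$, the same force extended by zero would give a
lifespan at least $c|\log\eps|^2$. The proof uses the vertical periodicity
and does not apply to $\Omega=\R^3$.}
\end{Rem}

We write $(\nabla u)_{ij}=\d_ju_i$, $(v\otimes\xi)z=(\xi\cdot z)v$,
$\nabla^\perp=(-\d_2,\d_1)$ and $\{F,G\}=\nabla^\perp F\cdot\nabla G$. The
constants $c$ and $C$, and those implied by $\lesssim$ and $\approx$, do not
depend on $\eps$. All cut-off functions and compactly supported mollifiers are
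rescalings of fixed Gevrey functions.

Section~\ref{rossby} is devoted to the excitation of the Rossby wave.
Section~\ref{cascade}, which is valid for any $b$, shows that a strong enough
instability of~(\ref{ray}) leads to a singularity. In Section~\ref{final} we
show that the Rossby wave has such an instability, and we prove both theorems.

\section{Study of the Rossby waves}\label{rossby}

In this section we assume (H1)--(H3). The reflection $x_2\mapsto-x_2$ changes
the sign of $b$, so we may suppose that $b'<0$ on $(r_0,r_1)$. We set
$$
y=\log r,\qquad y_i=\log r_i,\qquad V(y)=-rb'(r).
$$
Thus $V=0$ for $y\leq y_0$, $V>0$ on $(y_0,y_1)$ and $V<0$ on $(y_1,y_2]$.
For some small $d>0$ we have $V'\geq0$ on $[y_0,y_0+d]$ and $V'\leq0$ on
$[y_1-d,y_1]$.

For a horizontal flow $u=\nabla^\perp\psi(t,x_h)$, the curl of~(\ref{E}) reads
\begin{equation}\label{vort}
\d_t\Delta\psi+\{\psi,\Delta\psi\}-\frac{V}{\eps r^2}\,\d_\theta\psi=g,
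\qquad g=\d_1f_2-\d_2f_1 .
\end{equation}
Given a large number $N$, let
\begin{equation}\label{sigma}
\sigma=\frac1{\eps N^2},\qquad\vt=\theta-\sigma t,\qquad
\HH_m=\d_y^2-m^2+N^2V .
\end{equation}
The function $\Phi(y)\cos m\vt$ solves the linear homogeneous part
of~(\ref{vort}) if and only if $\HH_m\Phi=0$. We only need $m=1$ and $m=2$.

\subsection{Description of the modes}

We say that a function depending on $N$ is \emph{negligible in the barrier} if
each of its derivatives is $O(e^{-cN})$ on each compact subset of
$(y_1,y_2]$, where $c>0$ depends on the subset.

\begin{Lem}\label{modes}
{\sl For $m=1,2$ and $N$ large, there is a real solution $\Phi_m$ of
$\HH_m\Phi_m=0$, with $\Phi_m(y_2)=0$, which is negligible in the barrier and
satisfies
\begin{gather}
\sup_{[y_0,y_2]}\big(|\Phi_m|+|\Phi_m'|\big)\lesssim N,\qquad
\int_{y_0}^{y_2}|V|\,\Phi_m^2\,dy\lesssim1,\label{upper}\\
|\Phi_m(y_0)|+|\Phi_m'(y_0)|\gtrsim N^{1/12}.\label{gain}
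\end{gather}
There is a point $y_*\in[y_0+d,y_1-d]$ at which $\Phi_m'=0$ and
$|\Phi_m|\approx1$. Finally, for every large $N_0$ there is
$N\in[N_0,CN_0]$ such that $\Phi_1$ is a multiple of $e^y$ for $y\leq y_0$.}
\end{Lem}

\begin{proof}
For a solution $\Phi$ of $\HH_m\Phi=0$, set
$$
E=\Phi'^2+(N^2V+1)\Phi^2,\qquad \widetilde E=\frac E{N^2V+1}
\qquad\hbox{on }[y_0,y_1].
$$
Then
\begin{equation}\label{energies}
\begin{aligned}
E'&=N^2V'\Phi^2+2(m^2+1)\Phi\Phi',\\
\widetilde E'&=-\frac{N^2V'\Phi'^2}{(N^2V+1)^2}
+\frac{2(m^2+1)\Phi\Phi'}{N^2V+1}.
\end{aligned}
\end{equation}
We take $\Phi(y_2)=0$ and normalize by $E(y_0+d)=N^2$. On $[y_0+d,y_1-d]$ we
have $|E'|\lesssim E$, so $E\approx N^2$. By Sturm comparison $\Phi$ has at
least two zeros there, and a critical point between them provides $y_*$. On
the two end intervals, the sign of $V'$ and~(\ref{energies}) give
$E\lesssim N^2$.

On $[y_1,y_2]$ we have $\Phi''=(m^2+N^2|V|)\Phi$ and $\Phi(y_2)=0$. Hence
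$|\Phi|$ and $|\Phi'|$ are non-increasing, and
$$
N^2\int_{y_1}^{y_2}|V|\Phi^2\,dy\leq|\Phi\Phi'|(y_1)\lesssim N^2 .
$$
This proves~(\ref{upper}). Comparison with decreasing exponentials, together
with the equation, shows that $\Phi$ is negligible in the barrier.

To prove~(\ref{gain}), choose $\bar y\in(y_0,y_0+d)$ such that
$V(\bar y)=N^{-1/3}$. On $[\bar y,y_0+d]$ we use the adiabatic invariant
$$
I=I_0+\tfrac12V'V^{-3/2}\Phi\Phi',\qquad
I_0=V^{-1/2}\Phi'^2+N^2V^{1/2}\Phi^2 .
$$
A direct computation gives
$$
I'=\Big(2m^2V^{-1/2}+\tfrac12(V'V^{-3/2})'\Big)\Phi\Phi'
+\tfrac12m^2V'V^{-3/2}\Phi^2 .
$$
Since $|\Phi\Phi'|\leq I_0/2N$ and $V\geq N^{-1/3}$, we have $I\approx I_0$
and $|I'|\lesssim N^{-1/6}I$. Therefore $I_0(\bar y)\approx N^2$, which means
that $\widetilde E(\bar y)\approx N^{1/6}$. On $[y_0,\bar y]$,
(\ref{energies}) gives $\widetilde E'\leq C\widetilde E$. So
$\widetilde E(y_0)\gtrsim N^{1/6}$, and this is~(\ref{gain}).

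The argument of the vector $(\Phi_1,\Phi_1')$ at $y_0$, followed continuously
from $y_2$, is a continuous function of $N$. Up to a bounded error, its
absolute value is $\pi$ times the number of zeros of $\Phi_1$ in $(y_0,y_2)$.
By Sturm comparison this number lies between $cN$ and $CN$. The argument
therefore varies by more than $\pi$ on an interval $[N_0,C'N_0]$, and
$\Phi_1'(y_0)=\Phi_1(y_0)$ for some $N$ in that interval.
\end{proof}

The lower bound~(\ref{gain}) allows us to solve $\HH_m\Theta=S$ without any
non-resonance condition. The price is an error which is located where $b$ is
constant and does not oscillate in $y$.

\begin{Lem}\label{corrector}
{\sl Let $S$ be smooth on $(-\infty,y_2]$, zero for $y\leq y_0$ and negligible
in the barrier, each derivative being bounded by a power of $N$. Then
$\HH_m\Theta=S+h$ for some smooth $\Theta$ and $h$ with the following
properties. The function $\Theta$ vanishes for $y\leq y_0-1$, is negligible in
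the barrier, and each of its derivatives is bounded by a power of $N$. The
function $h$ is supported in $[y_0-1,y_0]$, and for all $k$
$$
\|h\|_{C^k}\leq C_kN^{-1/12}\Big|\int_{y_0}^{y_2}S\,\Phi_m\,dy\Big| .
$$}
\end{Lem}

\begin{proof}
We first solve $\HH_m\Theta=S$ on $[y_1,y_2]$ with zero boundary values. By
the maximum principle and the equation, $\Theta$ is polynomially bounded with
its derivatives, and negligible in the barrier. We continue it as a solution
to the left of $y_1$. The total variation of $\log(N^2V+1)$ on $[y_0,y_1]$ is
$O(\log N)$, so (\ref{energies}) and Duhamel's formula give polynomial bounds
there too.

Subtracting a multiple of $\Phi_m$, we make $(\Theta,\Theta')(y_0)$ orthogonal
to $(\Phi_m,\Phi_m')(y_0)$. The absolute value of the Wronskian at $y_0$ is
then the product of the lengths of these two vectors. By Green's formula it
equals $|\int S\Phi_m|$. Hence~(\ref{gain}) gives
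$$
|(\Theta,\Theta')(y_0)|\lesssim N^{-1/12}\Big|\int S\Phi_m\Big| .
$$
For $y\leq y_0$ we have $\Theta''=m^2\Theta$. It remains to multiply $\Theta$
by a fixed cut-off function, equal to $0$ for $y\leq y_0-1$ and to $1$ for
$y\geq y_0$.
\end{proof}

\subsection{A strong wave generated by a weak force}

Let
$$
\Lambda=|\log\eps|,\qquad T_0=\frac1{4\Lambda},
$$
and let $N\approx\Lambda^{100}$ be given by the last statement of
Lemma~\ref{modes}. Then $\sigma$ is larger than any power of $\Lambda$. We
denote by $\OO(\sigma^{-j})$ any function $F(t,x_h)$ such that
$|\d_t^i\d_x^\alpha F|\leq\Lambda^{C_{i,\alpha}}\sigma^{i-j}$ for all $i$ and
$\alpha$.

\begin{Prop}\label{wave}
{\sl For small $\eps$, (\ref{E}) has a smooth horizontal solution $u_0(t,x_h)$
on $[0,1]$, with a smooth force $f_0$ such that for all $s$
$$
\sup_t\|f_0(t)\|_{H^s}\leq C_s\Lambda^{-2}.
$$
Both vanish near $t=0$ and for $r\geq r_2$. The flow map $X(t,\cdot)$ of $u_0$
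is ${\rm Id}+\OO(\sigma^{-1})$, and $u_0$ and $X$ are $2\pi/\sigma$-periodic
for $t\geq T_0$. There are a point $x_*$ with $r<r_1$ and a number $A$ with
$|A|\approx\Lambda^4$ such that, for $t\geq T_0$,
\begin{equation}\label{shear0}
\nabla u_0(t,X(t,x_*))=A\cos(\sigma t)\,e_2\otimes e_1+O(\Lambda^4N^{-2}).
\end{equation}}
\end{Prop}

\begin{proof}
\emph{The stream function.} Let $\Psi=\Phi_1$ and $W=e^{-2y}V$. We apply
Lemma~\ref{corrector} to
$$
S_1=-N^2V\Psi\quad(m=1),\qquad S_2=\tfrac14N^2W'\Psi^2\quad(m=2),
$$
and call the results $(\Theta_1,h_1)$ and $(\Theta_2,h_2)$. By~(\ref{upper}),
$$
\Big|\int S_1\Phi_1\Big|\lesssim N^2,\qquad
\Big|\int S_2\Phi_2\Big|=\frac{N^2}4\Big|\int W(\Psi^2\Phi_2)'\Big|
\lesssim N^3 .
$$
Let $a(t)=\Lambda^4N^{-2}\chi(t/T_0)$, where $\chi=0$ near $0$ and $\chi=1$ on
$[1,\infty)$, and let
$$
\psi^\sharp=a\Psi\cos\vt
+\sigma^{-1}\big(a'\Theta_1\sin\vt+a^2\Theta_2\cos2\vt\big).
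$$
Near $r=0$ this is a linear function of $x_h$. We multiply $\Psi$, $\Theta_1$
and $\Theta_2$ by a fixed cut-off function which vanishes near $y_2$ and
equals $1$ up to $(y_1+y_2)/2$, and we extend them by zero. This changes
them by $O(e^{-cN})$, which is smaller than any power of $\eps$.

We insert $\psi^\sharp$ in~(\ref{vort}) and multiply by $r^2$. The terms of
order $\sigma$ cancel. Since $\Delta(\Psi\cos\vt)=-N^2W\Psi\cos\vt$, the terms
of order $\sigma^0$ are
$$
a'(S_1-\HH_1\Theta_1)\cos\vt+2a^2(\HH_2\Theta_2-S_2)\sin2\vt .
$$
Therefore
\begin{equation}\label{residual}
g=r^{-2}\big(-a'h_1\cos\vt+2a^2h_2\sin2\vt\big)+\OO(\sigma^{-1}).
\end{equation}
The two explicit terms are $O(\Lambda^5N^{-1/12})$ and $O(\Lambda^8N^{-1})$ in
every $C^k_x$ norm, so $\|g(t)\|_{C^k}\leq C_k\Lambda^{-2}$. Note that
(\ref{residual}) remains true if we add to $\psi^\sharp$ a term
$\OO(\sigma^{-2})$. It also remains true if we add $\sigma^{-1}a^2$ times a
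radial function whose derivatives are bounded by powers of $\Lambda$.

\emph{The flow.} A slow drift of the particles could detune the instability of
Section~\ref{final}. To avoid it we prescribe the flow map rather than the
velocity. Let
$$
\Xi=-\sigma^{-1}a\Psi\sin\vt
+\sigma^{-2}\Big(a'(\Psi+\Theta_1)\cos\vt-\tfrac12a^2\Theta_2\sin2\vt\Big),
$$
mollified in $x_h$ at scale $\eps^{10}$. The mollification changes $\Xi$ by
$\OO(\sigma^{-10})$, and $\d_t\Xi=\psi^\sharp+\OO(\sigma^{-2})$. Let
$X(t,\cdot)=\exp(\nabla^\perp\Xi(t))$ be the time-one map of the field
$\nabla^\perp\Xi(t,\cdot)$, with $t$ frozen, and let $u_0=\d_tX\circ X^{-1}$.
The statements on $X$ and on periodicity are clear. By the formula for the
derivative of an exponential, $u_0=\nabla^\perp\psi$ with
$$
\psi=\int_0^1\d_t\Xi\circ\exp(-\tau\nabla^\perp\Xi)\,d\tau
=\d_t\Xi-\tfrac12\{\Xi,\d_t\Xi\}+\OO(\sigma^{-2}).
$$
Since $\{\Psi\sin\vt,\Psi\cos\vt\}=-r^{-2}\Psi\Psi'$, we get
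$$
\psi=\psi^\sharp-\frac{a^2}{2\sigma}\,\frac{\Psi\Psi'}{r^2}+\OO(\sigma^{-2}).
$$
The second term is radial, and constant in $x_h$ near $r=0$.
So~(\ref{residual}) holds for~$\psi$.

\emph{The force.} The field $F=\d_tu_0+u_0\cdot\nabla u_0+Ju_0$ is compactly
supported in the open disc and its curl is $g$. Hence $\int g=0$. Recall that
the Bogovski\u{\i} operator of a disc is a linear right inverse of the
divergence on $C_c^\infty$ functions of mean zero, with values in
$C_c^\infty$, which is bounded from $H^s$ to $H^{s+1}$ for all integers
$s\geq0$ \cite[Section~III.3]{Ga}. Rotating its values by a right angle gives
$f_0$, with curl $g$ and the required bound. Then $F-f_0$ is the gradient of a
function supported in the disc, so $u_0$ solves~(\ref{E}).

Finally let $x_*$ be the point $y=y_*$, $\theta=0$. There
$\d_1^2(\Psi\cos\vt)=-N^2W\Psi\cos\sigma t+O(1)$, and the other second
derivatives are $O(1)$. This gives~(\ref{shear0}) with
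$A=-\Lambda^4(W\Psi)(y_*)$.
\end{proof}

\section{From an instability to a singularity:\\ the cascade}\label{cascade}

In this section $b$ is arbitrary. Exponents denoted by $C$ are absolute, and
those denoted by $C_s$ depend only on $s$.

\subsection{Control of the derivatives}

\begin{Def}
{\sl Let $P\geq2$ and let $g(t)>0$. A smooth function $F$ has size $P$ with
weight $g$ if
$$
|\d^\alpha F|\leq g(t)\,P^{(|\alpha|+1)^2}
$$
for all derivatives $\d^\alpha$ in all its variables, time included. If $g=1$
we say that $F$ has size $P$. A flow of size $P$ on an interval $I$ is a
divergence-free field of size $P$ whose flow maps satisfy
$|\nabla X(t,t',\cdot)|\leq P$ for all $t,t'\in I$.}
\end{Def}

The size of a flow map always means that of $X-{\rm Id}$. A cut-off function
at scale $1/P$ has size $P^C$.

\begin{Lem}\label{size}
{\sl Let all time intervals have length at most $1$.

{\rm(i)} Sums, products, first derivatives and compositions of functions of
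size $P$ have size $P^C$. So does $1/F$ if $F\geq1/P$ has size $P$. In a
product the weights multiply.

{\rm(ii)} Suppose that a vector field, possibly depending on parameters, has
size $P$, and that $|\nabla X(t,t',\cdot)|\leq P$ for all $t,t'$. Then $X$ has
size $P^C$ in all its variables.

{\rm(iii)} Let $\d_tz={\mathcal A}z+S$ for $t\geq t_0$, with parameters.
Suppose that ${\mathcal A}$ has size $P$, that $S$ and $z(t_0)$ have size $P$
with weight $g$, and that the propagator from $t'$ to $t\geq t'$ is bounded by
$Pg(t)/g(t')$. Then $z$ has size $P^C$ with weight $g$.}
\end{Lem}

\begin{proof}
Part (i) follows from the formulas of Leibniz and Fa\`a di Bruno. At order $m$
they have at most $(Cm)^m$ terms, and $\sum(m_i+1)^2\leq4m^2$ when the
$m_i\geq1$ add up to~$m$.

In (ii), $X(t,t',\cdot)$ is the time-one map of a rescaled field in which $t$
and $t'$ are parameters. Parameters may be regarded as space variables with
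zero velocity, and by Duhamel's formula the first derivatives of the enlarged
flow are bounded by $P^C$. A derivative of order $m\geq2$ solves the
linearized equation. Its source consists of products of a derivative of order
$n$ of the field, with $2\leq n\leq m$, and $n$ derivatives of $X$ whose orders
$m_i$ add up to $m$. We have
$$
\textstyle\sum_i(m_i+1)^2\leq(m+1)^2-(n-1)(m-1).
$$
For $C'$ large, the factor $P^{C'(n-1)(m-1)}$ absorbs the propagator, the
bound $P^{C(n+1)^2}$ for the field, and the number $(Cn)^m$ of terms. The
bound $P^{C'(m+1)^2}$ follows by induction on $m$.

Part (iii) is proved in the same way. A term in which $j\geq1$ of the $m$
derivatives fall on ${\mathcal A}$ is absorbed because
$(m-j+1)^2\leq(m+1)^2-j(m+2)$. Time derivatives are then read from the
equation.
\end{proof}

\subsection{Insertion of a wave packet}

Let $(\xi,v)$ solve~(\ref{ray}), with $\xi$ and $v$ non-zero. We say that $v$
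is \emph{$P$-dominant} on an interval if every solution $(\xi,\tilde v)$ with
the same $\xi$ satisfies
$$
|\tilde v(t)|\leq P\,\frac{|v(t)|}{|v(t')|}\,|\tilde v(t')|
\qquad\hbox{for }t'\leq t .
$$
Adding $w$ to the velocity and $q$ to the pressure changes the force by
$$
\EE=\d_tw+u\cdot\nabla w+w\cdot\nabla u+w\cdot\nabla w+Jw+\nabla q .
$$
Below, $P_0(s,b)$ denotes a large number which depends only on $s$ and on a
bound for finitely many derivatives of $b$.

\begin{Prop}\label{packet}
{\sl For each integer $s\geq1$ there is $K=K(s)\geq1$ such that the following
holds for $P\geq\max(P_0(s,b),1/\eps)$. Let $u$ be a flow of size $P$ on an
interval $I$ starting at $t_0$, with $1/P\leq|I|\leq1$. Let $(\xi,v)$
solve~(\ref{ray}) along a trajectory $x(t)$. Suppose that $v$ is $P$-dominant
on $I$, and that
$$
|\xi(t_0)|=1,\qquad|v|\leq P,\qquad|v(t_0)|\leq P^{-K}.
$$
Then there are smooth $w$ and $q$, which vanish near $t_0$ and for
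$|x-x(t)|\geq1/P$, such that $u+w$ is a flow of size $P^K$ on $I$ and
$\|\EE\|_{C^s(I\times\Omega)}\leq1/P$. Moreover $u+w$ has a trajectory $x^+$
such that $|x^+-x|\leq P^{-2}$ and
\begin{equation}\label{newgrad}
\big|\nabla(u+w)(t,x^+(t))-\nabla u(t,x(t))-v\otimes\xi\big|\leq1/P
\qquad\hbox{on }I.
\end{equation}}
\end{Prop}

\begin{proof}
\emph{The linear problem.} Let $\tilde b$ be obtained from $b$ by a smooth
truncation of the frequencies larger than $P$, and let $\tilde J$ be the
corresponding matrix. Then $\tilde J$ has size $P^C$. For any exponent $n$
depending only on $s$, we have $\|J-\tilde J\|_{C^s}\leq P^{-n}$ if $P_0$ is
large.

We use Lagrangian coordinates $x=X(t,t_0,y)$, centred so that $x(t)$
corresponds to $y=0$. Set
$$
\eta=\xi(t_0),\quad F=\nabla_yX,\quad\xi(t,y)=F^{-T}\eta,\quad
D=F^{-T}\nabla_y,\quad g(t)=|v(t)| .
$$
We regard $M=\nabla u$ and $\tilde J$ as functions of $(t,y)$. We look for
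profiles $\alpha(t,y,\theta)$ and $\pi(t,y,\theta)$ which are $2\pi$-periodic
with mean zero in $\theta$, and such that $\xi\cdot\alpha=0$. For $S$ of mean
zero, the equation
\begin{equation}\label{linear}
{\mathcal L}(\alpha,\pi):=\d_t\alpha+(M+\tilde J)\alpha+\xi\,\d_\theta\pi=S
\end{equation}
amounts to
$\d_\theta\pi=|\xi|^{-2}\xi\cdot(S-(2M+\tilde J)\alpha)$, together with the
amplitude equation of~(\ref{ray}) for $\alpha$. In the latter $J$ is replaced
by $\tilde J$, and the source is the projection of $S$ on $\xi^\perp$.

The unknown $F^{-1}\alpha$ lies in the fixed plane $\eta^\perp$, and it solves
an ordinary differential equation whose coefficients have size $P^C$. At $y=0$,
and with $J$ in place of $\tilde J$, the propagator is bounded by
$P^Cg(t)/g(t')$. By Duhamel's formula and Gronwall's lemma, this bound
persists up to a factor $3$ if the coefficients are changed by at most
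$P^{-C}$. It therefore holds with $\tilde J$ on a ball $|y|\leq P^{-C_1}$,
where $C_1\geq2$ is absolute. For $S$ supported in this ball, let
${\mathcal S}S$ be the solution $(\alpha,\pi)$ of~(\ref{linear}) with
$\alpha(t_0)=0$. By Lemma~\ref{size}, if $S$ has size $P'\geq P$ with weight
$g$, then ${\mathcal S}S$ has size $P'^C$ with weight $g$. The support in $y$
is preserved.

Let $(\alpha^0,\pi^0)$ be the solution of the homogeneous equation with
$\alpha^0(t_0)=\chi(y)v(t_0)\sin\theta$, where $\chi$ is a cut-off function of
the ball and $\chi(0)=1$. It has size $P^C$ with weight $g$. Since $J-\tilde J$
is small, we also have
\begin{equation}\label{centre}
|\d_\theta\alpha^0(t,0,0)-v(t)|\leq P^{-3}.
\end{equation}

\emph{The nonlinear problem.} Let
$\Gamma=-|\xi|^{-2}\xi\wedge\d_\theta^{-1}\alpha$ and $\CC\alpha=D\wedge\Gamma$,
so that $\xi\wedge\d_\theta\Gamma=\alpha$. For a frequency $k\geq1$ we
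evaluate the profiles at $\theta=k\eta\cdot y$, and we set
$$
w=k^{-2}\,{\rm curl}_x\,\Gamma=k^{-1}\tilde\alpha,\qquad
\tilde\alpha=\alpha+k^{-1}\CC\alpha,\qquad q=k^{-2}\pi .
$$
Then $\nabla\cdot w=0$. Since $\xi\cdot\alpha=0$, we find
\begin{gather*}
\EE=k^{-1}{\mathcal L}(\alpha,\pi)+k^{-2}\NN(\alpha,\pi)+(J-\tilde J)w,\\
\NN(\alpha,\pi)=(\d_t+M+\tilde J)\CC\alpha+D\pi
+\tilde\alpha\cdot D\tilde\alpha+(\xi\cdot\CC\alpha)\,\d_\theta\tilde\alpha .
\end{gather*}
Write $\langle\cdot\rangle$ for the mean in $\theta$, and define
$$
\NN^i=\NN(\alpha^i,\pi^i),\qquad
(\alpha^{i+1},\pi^{i+1})=(\alpha^0,\pi^0)
-k^{-1}{\mathcal S}\big(\NN^i-\langle\NN^i\rangle\big).
$$
The map $\NN$ is quadratic and $g^2\leq Pg$. By induction, for $1\leq i\leq s$
the functions $k^i(\alpha^i-\alpha^{i-1})$, $k^i(\pi^i-\pi^{i-1})$ and
$k^i(\NN^i-\NN^{i-1})$ have size $P^{C_s}$ with weight $g$, uniformly in $k$.
With $(\alpha,\pi)=(\alpha^s,\pi^s)$ we obtain
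$$
\EE=k^{-2}\langle\NN^{s-1}\rangle+k^{-2}(\NN^s-\NN^{s-1})+(J-\tilde J)w .
$$
The first term does not depend on $\theta$. In the second, each derivative in
$(t,x)$ costs at most one power of $k$. So both are $O(k^{-2}P^{C_s})$ in
$C^s$. We choose $k=P^{K_1}$ with $K_1=K_1(s)$ large, and then $n$ large enough
for the third term.

It remains to multiply $w$ and $q$ by a cut-off function $\varphi(t)$, which
vanishes near $t_0$ and equals $1$ after $t_0+P^{-C}$. On this short interval
$g\leq2P^{-K}$, so $w$ and $q$ are $O(P^{-K}(kP)^{C_s})$ in $C^{s+1}$. The
bound on $\EE$ follows if $K$ is large compared with $K_1$.

\emph{The new flow.} By Lemma~\ref{size}, $u+w$ has size $(kP)^{C_s}$. In the
variables $y$ and $\theta=k\eta\cdot y$, its trajectories solve
$$
y'=k^{-1}\varphi\,F^{-1}\tilde\alpha,\qquad
\theta'=k^{-1}\varphi\;\xi\cdot\CC\alpha .
$$
As a function of the independent variables $(y,\theta)$, this field is
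$O(P^{C_s}/k)$ in $C^1$. Its flow thus has gradient at most $2$, and the flow
maps of $u+w$ have gradient at most $CkP^2\leq P^K$. Let $x^+$ be the
trajectory starting from $y=0$. Along it $|y|+|\theta|\leq P^{C_s}/k$. Since
$$
\nabla w=\varphi\,\d_\theta\alpha^0\otimes\xi+O(P^{C_s}/k),
$$
and $|v|\leq2P^{-K}$ where $\varphi\neq1$, (\ref{centre}) gives
(\ref{newgrad}).
\end{proof}

\subsection{Coupling between two consecutive layers}

To a solution of~(\ref{ray}) we associate an orthonormal frame and two numbers:
\begin{equation}\label{murho}
\begin{gathered}
a_1=\frac v{|v|},\qquad a_2=\frac\xi{|\xi|},\qquad a_3=\pm a_1\wedge a_2,\\
\mu=a_2\cdot(2M+J)a_1,\qquad\rho=a_3\cdot(2M+J)a_1 .
\end{gathered}
\end{equation}
We shall see that a strong shear $A\,a_1\otimes a_2$ is unstable with rate
$\sqrt{A\mu}$, and that the instability lasts for a long time if $\rho/\mu$ is
small.

\begin{Def}\label{amp}
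{\sl Let $P\geq1/\eps$, $\ell=\log P$ and $0<t_1-t_0\leq1/2$. An amplifier of
size $P$ on $[t_0,t_1]$ is a flow of size $P$ on $[t_0,t_1+P^{-12}]$, together
with a trajectory and a solution $(\xi,v)$ of~(\ref{ray}) along it, such that
\begin{itemize}
\item[(A1)] $|v(t_0)|\leq\exp(-\ell^{3/2})|v(t_1)|$, and $|v|\leq P|v(t_1)|$
on $[t_0,t_1]$;
\item[(A2)] $v$ is $P$-dominant on $[t_0,t_1]$;
\item[(A3)] $\mu(t_1)\geq1/P$ and $|\rho(t_1)|\leq\ell^{-5}\mu(t_1)$.
\end{itemize}}
\end{Def}

\begin{Prop}\label{step}
{\sl Let $s\geq1$, and let $u$ be an amplifier of size $P\geq P_0(s,b)$ on
$[t_0,t_1]$, with trajectory $x$. There are smooth $w$ and $q$ on
$[t_0,t_1+P^{-12}]$, which vanish near $t_0$ and for $|x-x(t)|\geq1/P$, such
that
$$
\nabla\cdot w=0,\qquad
\|\EE\|_{C^s}\leq1/P,\qquad\|\nabla(u+w)(t_1)\|_{L^\infty}\geq P .
$$
Moreover $u+w$ is an amplifier of size $P_+\geq P^2$ on an interval
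$[t_1,t_2]$, with $t_2+P_+^{-12}\leq t_1+P^{-12}$, and its trajectory is
within $1/P$ of $x$.}
\end{Prop}

\begin{proof}
Let $Q=P^{12}$. It bounds $M$, $J$ and their time derivatives along $x$. Let
$n$ be a large absolute constant. We normalize $(\xi,v)$ by $|\xi(t_0)|=1$ and
$$
A:=|v(t_1)|\,|\xi(t_1)|=Q^n .
$$
We have $1/P\leq|\xi|\leq P$. On $[t_1,t_1+1/Q]$ the lengths of solutions
of~(\ref{ray}) change by at most a factor $2$. Since $\exp(-\ell^{3/2})$ is
smaller than any fixed negative power of $P$, (A1) and (A2) allow us to apply
Proposition~\ref{packet} on $[t_0,t_1+1/Q]$, with $Q^{n+1}$ in place of $P$.
We obtain a flow $u+w$ of size $P_+=Q^{(n+1)K}$. Along $x^+$ its coefficients
are
\begin{equation}\label{Mplus}
M_+=M+v\otimes\xi+O(Q^{-n}),\qquad J_+=J+O(Q^{-n}).
\end{equation}
It only remains to find a solution $(\zeta,z)$ of~(\ref{ray}), with
coefficients $M_+$ and $J_+$, which satisfies (A1)--(A3).

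\emph{Reduction to a scalar equation.} From now on $\mu$ and $\rho$ denote the
values at $t_1$, and we orient $a_3$ so that $\rho\geq0$. Let
$\ell_+=\log P_+$ and
\begin{gather*}
\beta=\rho/\mu,\qquad\kappa=\ell_+^{-2},\qquad h=\sqrt{\mu/A},\\
\tau=\sqrt{A\mu}\,(t-t_1)\in[0,\tau_*],\qquad\tau_*=\ell_+^8 .
\end{gather*}
We let $t_2$ correspond to $\tau_*$. The ratio $\ell_+/\ell$ depends only on
$s$. So for $P_0$ large we have $\beta\leq\ell^{-5}\leq\kappa^2$ and
$\ell_+\leq Q$. We write $\delta$ for any quantity bounded by $Q^{C-n/2}$, with
$C$ independent of $n$. Both $h$ and $t_2-t_1$ are of this form, so
$t_2+P_+^{-12}\leq t_1+1/Q$. On $[t_1,t_2]$ we have
$$
|v||\xi|=A(1+\delta),\qquad\mu(t)=\mu(1+\delta),\qquad
\rho(t)=\mu(\beta+\delta).
$$

By~(\ref{ray}) the frame rotates at a rate $O(Q)$, and
$$
a_1'=-(M+J)a_1+\mu(t)a_2+O(Q)a_1,\qquad a_2'=-M^Ta_2+O(Q)a_2 .
$$
Let $\zeta_i$ and $z_i$ be the components in this moving frame. In the
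equation for $\zeta_1$ the terms containing $\zeta_2$ cancel, and
(\ref{Mplus}) gives
\begin{gather*}
\zeta_1'=-\rho(t)\zeta_3+O(Q|\zeta_1|+Q^{-n}|\zeta|),\\
\zeta_2'=-|v||\xi|\,\zeta_1+O(Q|\zeta|),\qquad\zeta_3'=O(Q|\zeta|).
\end{gather*}
In the variables $(\zeta_1/h,\zeta_2,\zeta_3)$ and $\tau$, this is a
perturbation of order $\delta$ of a nilpotent system, whose propagator is
polynomial in $\tau\leq Q^8$. With initial value $(-\kappa,0,1)$ we get
\begin{equation}\label{zeta}
(\zeta_1/h,\zeta_2,\zeta_3)=(-\dot\phi,\phi,1)+\delta,\qquad
\phi=\kappa\tau+\tfrac12\beta\tau^2,
\end{equation}
where dots denote derivatives in $\tau$. We set $R=(1+\phi^2)^{1/2}$ and note
that
\begin{equation}\label{phi}
\dot\phi^2=\kappa^2+2\beta\phi\leq3\kappa^2R,\qquad
\ell_+^6\leq\phi(\tau_*)\leq\ell_+^{12}.
\end{equation}

Next write $(z_1,z_2,z_3)=(Z_1,hZ_2,hZ_3)$ and $|Z|=|Z_1|+|Z_2|$. The
constraint $\zeta\cdot z=0$ gives $Z_3=\dot\phi Z_1-\phi Z_2+\delta|Z|$. The
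pressure coefficient in~(\ref{ray}) is
$$
\Pi:=\frac{\zeta\cdot(2M_++J_+)z}{|\zeta|^2}
=\mu\Big(\frac{(\phi+\beta)Z_1-2\dot\phi Z_2}{R^2}+\delta|Z|\Big).
$$
The first two components of the amplitude equation are
$$
z_1'=-|v||\xi|\,z_2+O(Q^C|Z|),\qquad
z_2'=-\mu(t)z_1+\zeta_2\Pi+\delta|Z| .
$$
Since $h\sqrt{A\mu}=\mu\geq1/Q$, they become
\begin{equation}\label{Z}
\begin{aligned}
\dot Z_1&=-Z_2+\delta|Z|,\\
\dot Z_2&=-Z_1+\frac\phi{R^2}\big((\phi+\beta)Z_1-2\dot\phi Z_2\big)+\delta|Z| .
\end{aligned}
\end{equation}
The errors are linear in $(Z_1,Z_2)$. Without them, (\ref{Z}) is the model
equation
\begin{equation}\label{model}
\frac d{d\tau}\big(R^2\dot Z_1\big)=(1-\beta\phi)Z_1 .
\end{equation}

\emph{Growth.} We use the Liouville transformation
$$
\lambda=\int_0^\tau\frac{d\tau'}R,\qquad Z_1=R^{-1/2}G,\qquad
Z_2=-R^{-3/2}\big(H-\tfrac12\dot RG\big).
$$
We have $\dot R^2=\dot\phi^2-\dot\phi^2/R^2$ and
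$R\ddot R=\beta\phi+\dot\phi^2/R^2$. So (\ref{model}) becomes
$\d_\lambda G=H$, $\d_\lambda H=\omega G$, where by~(\ref{phi})
$$
\omega=1-\beta\phi+\frac{\dot R^2}4+\frac{R\ddot R}2
=1+\frac{\kappa^2}4+\frac{\dot\phi^2}{4R^2}\in[1,2].
$$
Let $(G,H)$ be the solution with $G(0)=H(0)=1$. The ratio $Y=H/G$ solves
$\d_\lambda Y=\omega-Y^2$, so $1\leq Y\leq\sqrt2$ and $G\geq e^\lambda$. The
system preserves the componentwise order. Its propagator from $\lambda'$ to
$\lambda\geq\lambda'$ is therefore bounded by $CG(\lambda)/G(\lambda')$.

The transformation, its inverse and the length of the interval are all bounded
by $Q^C$. By Duhamel's formula with weight $G$, the exact system~(\ref{Z})
satisfies the same propagator bound in the variables $(G,H)$, and its solution
with initial value $(1,1)$ is $(G,H)+\delta G$. This defines $z$, and
$$
|z|=R^{-1/2}G\,(1+\delta).
$$
For $\tau\leq1/\kappa$ we have $R\leq2$, so $\lambda(\tau_*)\geq\ell_+^2/2$.
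As $G$ is increasing and $1\leq R\leq2\ell_+^{12}$, (A1) holds with $P_+$.
Returning to the variables $z$ costs at most $Q^C/h\leq P_+$ in the
propagator, so (A2) holds too.

\emph{The new frame.} At time $t_2$ set $\nu=(Y-\dot R/2)/R$. Then
$$
Z_2/Z_1=-\nu+\delta,\qquad Z_3/Z_1=\dot\phi+\phi\nu+\delta .
$$
Up to errors $\delta$, the frame associated with $(\zeta,z)$ is
$$
a_1^+=a_1,\qquad a_2^+=(\phi a_2+a_3)/R,\qquad a_3^+=(-a_2+\phi a_3)/R .
$$
The numbers $\mu_+$ and $\rho_+$ only involve the vector
$$
(2M_++J_+)z=2|v||\xi|\,z_2\,a_1+(2M+J)z+O(Q^{-n}|z|)
$$
modulo $z$. In it we may therefore replace $a_1$ by $-(z_2a_2+z_3a_3)/z_1$.
This shows that, modulo $z$,
$$
(2M_++J_+)\frac z{|z|}\equiv
\mu\Big((1-2\nu^2)\,a_2+\big(\beta+2\nu(\dot\phi+\phi\nu)\big)a_3+\delta\Big).
$$
Taking scalar products with $a_2^+$ and $a_3^+$, we obtain
\begin{align*}
R\,\mu_+/\mu&=\phi+\beta+2\nu\dot\phi+\delta,\\
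R\,\rho_+/\mu&=\beta\phi-1+2R^2\nu^2+2\nu R\dot R+\delta\\
&=\beta\phi-1+2Y^2-\tfrac12\dot R^2+\delta
=2Y^2-1-\frac{\kappa^2}2+\frac{\dot\phi^2}{2R^2}+\delta .
\end{align*}
We now fix $n$ so that all the quantities $\delta$ above are at most $1/Q$.
By~(\ref{phi}), $\nu\dot\phi$ and the last expression are bounded by absolute
constants. Hence $\mu_+\geq\mu/2$ and $|\rho_+|\leq C\ell_+^{-6}\mu_+$, which
gives~(A3).
\end{proof}

\subsection{Summation of the layers}

\begin{Cor}\label{blowup}
{\sl Let $s\geq3$. Let $u_0$ be a smooth solution of~(\ref{E}) on
$[0,t_1+P^{-12}]$ with smooth force $f_0$, both compactly supported in space.
Suppose that $u_0$ is an amplifier of size $P\geq P_0(s,b)$ on $[t_0,t_1]$,
with trajectory $x$. Then there are $T\leq t_1+P^{-12}$, a force
$f\in C^\infty([0,T]\times\Omega)$ and a smooth solution $u$ on $[0,T)$ such
that
$$
\|f-f_0\|_{C^s([0,T]\times\Omega)}\leq2/P,\qquad
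\limsup_{t\to T}\|\nabla u(t)\|_{L^\infty}=+\infty .
$$
Moreover $(u,f)=(u_0,f_0)$ for $t\leq t_0$ and for $|x-x(t)|\geq2/P$.}
\end{Cor}

\begin{proof}
We apply Proposition~\ref{step} repeatedly. This gives amplifiers $u_j$ of size
$P^{(j)}\geq P^{2^j}$ on intervals $[t_j,t_{j+1}]$, with $u_{j+1}=u_j+w_j$.
Here $w_j$ is extended by zero for $t\leq t_j$. At step $j$ we use an index
$s_j\geq s$ such that $P^{2^j}\geq P_0(s_j,b)$, and we can arrange that
$s_j\to\infty$.

The intervals $[t_{j+1},t_{j+1}+(P^{(j)})^{-12}]$ are nested and shrink to a
point $T$. So all the increments $\EE_j$ of the force are smooth on
$[0,T]\times\Omega$, and $\|\EE_j\|_{C^{s_j}}\leq1/P^{(j)}$. The series
$f=f_0+\sum\EE_j$ converges in $C^\infty([0,T]\times\Omega)$. The sum
$u=u_0+\sum w_j$ is finite on each compact subinterval of $[0,T)$, and it
solves~(\ref{E}) with force $f$. At time $t_{j+1}$ it coincides with $u_{j+1}$,
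so $\|\nabla u(t_{j+1})\|_{L^\infty}\geq P^{(j)}$.
\end{proof}

\section{The effect of a variable rotation:\\ a vanishing lifespan}\label{final}

\subsection{Parametric instability of the Rossby wave}

We return to the assumptions and notation of Section~\ref{rossby}.

\begin{Prop}\label{psi}
{\sl There is a constant $C_0\geq1$ such that, for small $\eps$, the flow $u_0$
of Proposition~\ref{wave} is an amplifier of size $P=\eps^{-C_0}$ on an
interval $[T_0,t_1]$, with $2T_0\leq t_1\leq3T_0$. The inequalities
{\rm(A1)--(A3)} are strict.}
\end{Prop}

\begin{proof}
Thanks to the mollification, $\Xi$ has size $\eps^{-C}$. The maps
$\exp(\tau\nabla^\perp\Xi)$ are $C^1$-close to the identity for $|\tau|\leq1$.
By Lemma~\ref{size}, $u_0$ is thus a flow of size $\eps^{-C_0}$ on $[0,1]$.

We work for $t\geq T_0$ along $x(t)=X(t,x_*)$, at any height, with
$$
\xi(t)=\nabla X(t,x_*)^{-T}\eta,\qquad
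\eta=\Big(\frac1{\sqrt2},\frac1{\sqrt2},\eta_3\Big),\qquad
\frac14\leq N^2b(x_*)\,\eta_3\leq1 .
$$
Then $\xi_3=\eta_3$ and $\xi=\eta+O(\Lambda^C/\sigma)$. All the coefficients
of~(\ref{ray}) are $2\pi/\sigma$-periodic. An orthonormal basis of $\xi^\perp$
is
$$
c_1=\frac{(-\xi_2,\xi_1,0)}{|\xi_h|},\qquad
c_2=\frac\xi{|\xi|}\wedge c_1=e_3+O(N^{-2}).
$$
We set $z=v\cdot c_1+i\,v\cdot c_2$. Splitting the matrix of the amplitude
equation into its skew, scalar and trace-free symmetric parts gives
$$
z'=\big(i\,\omega(t)+e(t)\big)z+\gamma(t)\,\bar z ,
$$
with $\omega$ and $e$ real. The Coriolis term and the motion of the basis only
contribute to $\omega$, and
$$
\omega=\frac{b(x(t))\,\eta_3}{\eps|\xi|}+O(\Lambda^4).
$$
Since $M$ is trace-free,
$$
e=-\tfrac12(c_1\cdot Mc_1+c_2\cdot Mc_2)=-\tfrac12(\log|\xi|)' .
$$
Finally, by~(\ref{shear0}),
\begin{align*}
\gamma&=-\tfrac12(c_1\cdot Mc_1-c_2\cdot Mc_2)
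-\tfrac i2(c_1\cdot Mc_2+c_2\cdot Mc_1)\\
&=\tfrac14A\cos\sigma t+O(\Lambda^4N^{-2}).
\end{align*}

As $\eta_3$ runs through its range, the mean of $\omega$ varies continuously
from about $\sigma/4$ to about $\sigma$. We choose $\eta_3$ so that this mean
is exactly $\sigma/2$. The relative variations of $b(x(t))$ and $|\xi|$ are
$O(\Lambda^C/\sigma)$, so $\omega=\sigma/2+O(\Lambda^C)$. Hence $\omega$ has a
primitive $\Theta$ such that $\Theta-\sigma t/2$ is periodic and
$O(\Lambda^C/\sigma)$. Setting $z=|\xi|^{-1/2}e^{i\Theta}Z$, we get
$$
Z'=\gamma e^{-2i\Theta}\,\overline Z .
$$
The coefficient is $2\pi/\sigma$-periodic and bounded by $C|A|$, and its mean
is $\frac A8(1+o(1))$. The monodromy matrix on $({\rm Re}\,Z,{\rm Im}\,Z)$ is
therefore
$$
{\rm Id}+\frac{2\pi}\sigma\,\frac A8
\left(\begin{pmatrix}1&0\\0&-1\end{pmatrix}+o(1)\right).
$$
It has two positive eigenvalues, with almost orthogonal eigenvectors. The
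larger one is $e^{2\pi\lambda/\sigma}$ with $\lambda\approx\Lambda^4$. The
corresponding solution satisfies $|v(t)|\approx e^{\lambda t}$, and the
propagator is bounded by $Ce^{\lambda(t-t')}$. This gives (A2). It also gives
(A1) for any $t_1\geq2T_0$, because $\lambda T_0\approx\Lambda^3$ while
$\ell=C_0\Lambda$.

The argument of $z$ turns at speed $\sigma/2+O(\Lambda^C)$. So we can choose
$t_1\in[2T_0,3T_0]$ such that $z(t_1)$ is real. At that time $a_1=\pm c_1$ and
$a_3=\pm c_2$, and~(\ref{murho}) gives
$$
|\mu|=\frac{|b|\,|\xi_h|}{\eps|\xi|}+O(\Lambda^4)\approx\frac1\eps,\qquad
|\rho|=\frac{|b\,\eta_3|}{\eps|\xi|}+O(\Lambda^4)\approx\frac1{\eps N^2}.
$$
Replacing $v$ by $-v$ if necessary, we have $\mu>0$. Since
$N^{-2}\approx\Lambda^{-200}$, (A3) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For small $\eps$ we have $P=\eps^{-C_0}\geq P_0(s,b)$, so
Corollary~\ref{blowup} applies to $u_0$. It gives a singularity at a time
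$T\leq3T_0+P^{-12}\leq1/\Lambda$. The modifications of $u_0$ and $f_0$ are
supported near $x(t)$, hence in $\{r\leq r_2\}\times\T$. Therefore
$$
\sup_t\|f(t)\|_{H^s}\leq C_s\Lambda^{-2}+C_s/P\leq1/\Lambda .\qedhere
$$
\end{proof}

\subsection{Generic rotation vectors}

We say that $b$ has property $(S_n)$ if, for some $\eps<1/n$, there is a smooth
force, compactly supported in space, zero near $t=0$ and of norm at most $1/n$
in $L^\infty_tH^n$, for which the solution starting from rest blows up at a
time $T\leq1/n$. By Theorem~\ref{main}, (H1)--(H3) imply $(S_n)$ for all
$n\geq3$.

\begin{Lem}\label{baire}
{\sl There is a dense $G_\delta$ subset ${\mathcal G}$ of ${\mathcal B}$ whose
elements satisfy $(S_n)$ for all $n\geq3$.}
\end{Lem}

\begin{proof}
Let $b\in{\mathcal B}$ satisfy (H1)--(H3). We claim that $(S_n)$ holds in a
neighbourhood of $b$. The threshold $P_0(n,\cdot)$ is uniform near $b$. We fix
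$\eps$ so small that $\eps^{-C_0}$ exceeds it and that $\Lambda\geq2n$, and we
consider the flow $u_0$ built for $b$. If $b$ is replaced by $\hat b$, the same
flow solves~(\ref{E}) with the force
$f_0+\eps^{-1}(\hat b-b)\,u_0\wedge e_3$. The solutions of~(\ref{ray}) depend
continuously on $\hat b$, so the strict inequalities (A1)--(A3) persist for
$\hat b$ close to~$b$. Corollary~\ref{blowup} proves the claim.

By Baire's theorem it is now enough to check that the functions satisfying
(H1)--(H3) are dense in ${\mathcal B}$. After a slight dilation, an element of
${\mathcal B}$ equals $b_0$ on some small disc contained in $D$. In that disc
we add an arbitrarily small multiple of a rescaled copy of the bump
in~(\ref{example}).
\end{proof}

\subsection{A force independent of the Rossby number}

\begin{proof}[Proof of Theorem~\ref{generic}]
Suppose that $b$ satisfies $(S_n)$ for all $n$. We place forces $g_n$, adapted
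to values $\eps_n$, on intervals accumulating at $t=0$. Just before $g_n$ acts,
a small correction $c_n$ brings the solution with $\eps=\eps_n$ back to rest.

We start with $\tau_1=1/4$. Given $\tau_n$, we choose $\eps_n<1/n$ and a force
$g_n$ such that the solution which is at rest at time $2\tau_n$ blows up before
$3\tau_n$. We continue $g_n$ after the singular time by its final value
multiplied by a cut-off function in time. We can thus assume that
$g_n\in\bigcap_sC_tH^s$ is supported in $[2\tau_n,3\tau_n]$, with
$\|g_n\|_{L^\infty H^{2n+2}}\leq2^{-n}$.

Let $\varphi_n(t)$ be smooth, equal to $1$ for $t\leq\tau_n$ and to $0$ for
$t\geq2\tau_n$. Let $\tau_{n+1}\leq\tau_n/3$, let $F$ be a force supported in
$[0,3\tau_{n+1}]$ with $\|F\|_{L^\infty H^{2n+3}}\leq1$, and let $U$ be the
solution from rest with force $F$ and $\eps=\eps_n$. Then $\varphi_nU$ is the
solution with force $F+c_n[F]$, where
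$$
c_n[F]=\varphi_n'U+(\varphi_n^2-\varphi_n)\,U\cdot\nabla U
$$
is supported in $[\tau_n,2\tau_n]$. By the energy estimates at fixed $\eps_n$,
we can choose $\tau_{n+1}$ so small that, for all such $F$, the solution $U$
exists on $[0,1]$ and
\begin{equation}\label{cn}
\|U\|_{L^\infty H^{2n+3}}\leq1,\qquad
\|c_n[F]\|_{L^\infty H^{2n+2}}\leq2^{-n}.
\end{equation}
By propagation of regularity, $\|c_n[F]\|_{L^\infty H^s}$ is bounded in terms
of $n$, $s$ and $\|F\|_{L^\infty H^{s+1}}$, for every $s$.

For each integer $k$ we define, by descending induction on $n\leq k$,
$$
F_n^k=\sum_{n<m\leq k}(g_m+c_m^k),\qquad c_n^k=c_n[F_n^k].
$$
This is allowed by~(\ref{cn}), since the terms act on disjoint time intervals.
We claim that for all $n$ and all $j\geq0$, $c_n^k$ is bounded in
$L^\infty H^{2n+2+j}$ uniformly in $k$. For $j=0$ this is~(\ref{cn}). For
$j\geq1$ we need a bound on $F_n^k$ in $H^{2n+3+j}$. All but finitely many
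terms are covered by~(\ref{cn}) and the bound on $g_m$. The other $c_m^k$ are
covered by induction on $j$, because $2n+3+j\leq2m+2+(j-1)$ for $m>n$.

It follows from the equation that the corresponding solutions
$\varphi_nU_n^k$, and the corrections $c_n^k$, are bounded in
${\rm Lip}([0,1];H^s)$ for all $s$, uniformly in $k$. Along a diagonal
subsequence they converge locally uniformly, with all space derivatives, and
the limits keep these bounds. Let $c_n$ be the limit of $c_n^k$, and set
$$
f=\sum_{n\geq1}(g_n+c_n).
$$
By~(\ref{cn}) this series converges in $C([0,1];H^s)$ for every $s$. On
$[0,2\tau_n]$, the limit of $\varphi_nU_n^k$ is the solution of~(\ref{E}) with
$u^0=0$, force $f$ and $\eps=\eps_n$. It vanishes at time $2\tau_n$, and
$f=g_n$ on $[2\tau_n,3\tau_n]$. By uniqueness,
$T_{\eps_n}(0,f)\leq3\tau_n$, which tends to zero. In view of
Lemma~\ref{baire}, the theorem is proved.
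\end{proof}

\end{document}
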